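# The superfluid density of the two-dimensional lattice Bose gas cannot vanish continuously

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a universal lower bound on the superfluid density $\rho_{\rm s}$ of the two-dimensional Bose–Hubbard gas, defined through the winding number distribution in the thermodynamic limit. For every on-site repulsion, chemical potential and positive temperature there are only two possibilities. Either correlations decay exponentially and $\rho_{\rm s}=0$, or they decay on average no faster than the inverse distance and $\rho_{\rm s}\lambda^2\ge 1/18$, where $\lambda$ is the thermal wavelength. The first case holds on an open set of parameters, so $\rho_{\rm s}$ jumps at every transition between the two. The particle density is always continuous. This is the discontinuity predicted by Nelson and Kosterlitz, with a smaller constant than their value $4$.

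## 1 Introduction and main result

### 1.1 Introduction

Bosons in two dimensions do not condense at positive temperature [19]. Helium films and planar atomic gases nevertheless become superfluid, through the Berezinskii–Kosterlitz–Thouless transition [6, 22], whose experimental signature is a discontinuity of the superfluid density [8, 10].

Rigorous work on the gas has mostly concerned its free energy. For a dilute gas with density $\rho$ and scattering length $a$, Deuchert, Mayer and Seiringer [11] and Mayer and Seiringer [25] proved that

$$
f(\beta,\rho)=f_0(\beta,\rho)+\frac{4\pi\rho^2}{|\ln a^2\rho|}\Big(2-\Big[1-\frac{\beta_{\rm c}}{\beta}\Big]_+^2\Big)(1+o(1)),\qquad \beta_{\rm c}=\frac{\ln|\ln a^2\rho|}{4\pi\rho},\tag{1.1}
$$

as $a^2\rho\to0$ with $\beta\rho\gtrsim1$. Here $f_0$ is the free energy of the ideal gas. See [17] for a second order upper bound, and [30] for exponential decay of correlations on the high temperature side.

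The quantity $\rho[1-\beta_{\rm c}/\beta]_+$ in (1.1) plays the role of the superfluid density, and it vanishes continuously. Nelson and Kosterlitz [27] predicted that the true superfluid density obeys

$$
\rho_{\rm s}=0\qquad\text{or}\qquad\rho_{\rm s}\lambda^2\ge4,\tag{1.2}
$$

whatever the interaction, with equality at the transition. This jump is below the resolution of (1.1). The aim of this article is to prove

$$
\rho_{\rm s}=0\qquad\text{or}\qquad\rho_{\rm s}\lambda^2\ge\tfrac1{18}\tag{1.3}
$$

for lattice bosons with on-site repulsion, with no restriction on density, coupling or temperature. At low filling this model is a standard realization of the dilute gas [26]. To our knowledge, no bound of the form (1.3) was known for an interacting quantum gas.

The closest earlier results concern classical models. For the XY model, slow decay at low temperature was proved in [15] and again in [4, 13], and Chayes [9] showed that the spin-wave stiffness is discontinuous. Lammers [23] proved a dichotomy, with a gap in the effective temperature, for the associated height functions. The proofs in [9, 23] use positive association, which is not available for bosons. We use instead a representation of the gas as a non-planar monomer–dimer model.

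Our result falls short of the full prediction in three respects. The constant in (1.3) is universal but not sharp. The method does not cover the continuum potentials of [11, 25]. Finally, we do not prove that the second case occurs, although it is expected to at low temperature outside the Mott phases. Our theorem describes every transition that does occur.

### 1.2 The model

Let $\Lambda_L=(\mathbb Z/L\mathbb Z)^2$ with $L\ge3$, and let $|x|$ be the Euclidean distance from the origin on this torus. On the bosonic Fock space over $\Lambda_L$ we consider

$$
H(h,B)=-t\sum_x\sum_{|e|=1}{\rm e}^{B\cdot e}a^\dagger_{x+e}a_x+\sum_x\Big(\frac U2n_x(n_x-1)-\mu n_x-h(a_x+a_x^\dagger)\Big),\tag{1.4}
$$

where $n_x=a_x^\dagger a_x$, $t>0$, $\mu\in\mathbb R$ and $U\in(0,\infty]$. The value $U=\infty$ means the restriction to $n_x\le1$. The physical Hamiltonian is $H(0,0)$. The source $h\ge0$ and the imaginary vector potential $B\in\mathbb R^2$ serve as probes. We put

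$$
\psi_L(h,B)=L^{-2}\ln{\rm Tr}\,{\rm e}^{-\beta H(h,B)} .
$$

Expanding in the off-diagonal part of $H$ writes the trace as a sum over world lines with nonnegative weights, also for $B\neq0$. In particular, $\psi_L$ is convex in $(B,\mu,\ln t)$. It is also even in $B$.

For $h=0$ all world lines are closed. Their total displacement is $LW$, where $W\in\mathbb Z^2$ is the winding number. Hence

$$
p_L(B):=\psi_L(0,B)-\psi_L(0,0)=L^{-2}\ln\mathbb E\,{\rm e}^{LB\cdot W}.
$$

The superfluid density is the parameter of the Gaussian weight $\exp(-\pi|W|^2/\rho_{\rm s}\lambda^2)$ that hydrodynamics assigns to $W$ [28, 29], where $\lambda^2=4\pi\beta t$. This weight gives $p_L(B)\to\beta t\rho_{\rm s}|B|^2$. Writing $\bar p_L(r)$ for the average of $p_L$ over the circle $|B|=r$, we therefore define

$$
\rho_{\rm s}=\liminf_{r\to0}\,\liminf_{L\to\infty}\frac{\bar p_L(r)}{\beta t\,r^2}.\tag{1.5}
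$$

This is the formula of Pollock and Ceperley [28] with the thermodynamic limit taken before the second derivative in $B$. It is the analogue of the curvature of a crystal shape at the roughening transition [20].

For space-time points $X=(x,\sigma)$ and $Y=(y,\tau)$, with times in $\mathbb R/\beta\mathbb Z$ and $\vartheta=\tau-\sigma$ taken in $[0,\beta)$, the two-point function is

$$
G_L(X,Y)=\frac{{\rm Tr}\,{\rm e}^{-(\beta-\vartheta)H}a_y\,{\rm e}^{-\vartheta H}a_x^\dagger}{{\rm Tr}\,{\rm e}^{-\beta H}} .\tag{1.6}
$$

At equal times and $x\ne y$ it is the one-particle density matrix. We also set $\Gamma_L(x)=\int_0^\beta G_L((0,0),(x,\tau))\,{\rm d}\tau$.

### 1.3 Main theorem

In this subsection $G_L$ and $\Gamma_L$ refer to $h=0$ and $B=0$.

**Theorem 1** (Dichotomy and universal lower bound). *Let $t>0$, $U\in(0,\infty]$, $0<\beta<\infty$ and $\mu\in\mathbb R$. Exactly one of the following holds.*

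**(N)** *There are $C,\kappa>0$ such that, for all large $L$,*
$$
G_L(X,Y)\le C{\rm e}^{-\kappa|x-y|}\qquad\text{and}\qquad 0\le p_L(B)\le C{\rm e}^{-\kappa L}\quad\text{for }|B|\le\kappa .
$$
*In particular $\rho_{\rm s}=0$.*

**(S)** *For all $R\ge1$ and $L\ge2R+3$,*
$$
\sum_{R\le|x|_\infty\le R+1}\Gamma_L(x)\ge\frac1{2t}.\tag{1.7}
$$
*Moreover, there is an $r_0>0$ such that*
$$
\liminf_{L\to\infty}\bar p_L(r)\ge\frac{r^2}{72\pi}\qquad\text{for }0<r\le r_0 .\tag{1.8}
$$
*In particular $\rho_{\rm s}\lambda^2\ge1/18$.*

*The set of $(\beta,\mu)$ for which* (N) *holds is open.*

We call this set the normal phase. There, $\mathbb E|W|^2$ is exponentially small as well. In case (S) we do not bound $\mathbb E|W|^2$ from below. The constant $1/18$ does, however, also bound the usual response to a real twist in the presence of a small source, on logarithmic average over the source; see (2.15).

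Two further results complete the picture. With $E_n=\frac U2n(n-1)-\mu n$, the susceptibility of an isolated site is

$$
\chi_{\rm site}=\Big(\sum_{n\ge0}{\rm e}^{-\beta E_n}\Big)^{-1}\sum_{n\ge0}(n+1)\int_0^\beta{\rm e}^{-(\beta-\tau)E_n-\tau E_{n+1}}\,{\rm d}\tau .
$$

**Theorem 2** (Mean-field bound and continuity of the density).

1. *If $4t\chi_{\rm site}<1$, then* (N) *holds.*
2. *The pressure $\lim_L\beta^{-1}\psi_L(0,0)$ is differentiable in $\mu$, and its derivative, the particle density, is continuous in $(\beta,\mu)$.*

The condition in part 1 describes exactly the normal phase of the mean-field theory of [14]. It holds for small $\beta$, and at low temperature throughout the mean-field Mott lobes. Perturbative results on the Mott phase can be found in [12].

**Corollary 1** (Jump of the superfluid density). *As $(\beta,\mu)$ approaches a boundary point of the normal phase with $0<\beta<\infty$ from inside, the susceptibility $\liminf_L\sum_x\Gamma_L(x)$ diverges and the particle density is continuous. The superfluid density jumps from $0$ to a value of at least $1/(18\lambda^2)$.*

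Section 2 contains the proofs, preceded by a description of the main steps.

## 2 Proof of the main theorem

### 2.1 Outline of the proof strategy

We discretize time and give each space-time point many slots, each holding at most one particle. The on-site repulsion then becomes the constraint that world lines occupy different slots, and the gas becomes a bipartite monomer–dimer model. Superposing two configurations produces alternating paths, along which the two can be exchanged. This device goes back to Heilmann and Lieb [18] (see also [7]), and we use it in the way random currents are used in [1]. It yields two inequalities for the response $\chi(h)=\langle a_x^\dagger\rangle/h$.

The first is of Simon–Lieb type [31, 24], with the source present in only one of the two configurations. It gives a finite-volume criterion for exponential decay. When the criterion fails, $\chi(h)\gtrsim h^{-2/3}$, the mean-field exponent familiar from [2].

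The second bounds $\Delta_B\psi_L$ from below by the square of the logarithmic derivative of $\chi$. It is a hyperscaling inequality in the spirit of [16], and it is scale invariant only in two dimensions.

Averaging the second inequality over $\ln h$ and inserting the first gives (1.8), provided the criterion fails for all small $B$. We deduce this from the fact that the current is an integer whenever correlations decay exponentially. For related quantization phenomena see [3, 21].

Below, $C$ and $c$ denote positive constants that do not depend on $L$.

### 2.2 Preliminaries

Let $\mathsf G$ be a finite bipartite graph with vertex classes $I$ and $O$ and positive edge weights $w(e)$, and let $\eta\ge0$. A matching is a set of disjoint edges, and its monomers are the uncovered vertices. Its weight is the product of its edge weights, times $\eta$ for each monomer. We write $Z(\mathsf G)$ for the total weight and assume that it is positive. For a set $A$ of vertices let

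$$
\langle A\rangle=Z(\mathsf G\setminus A)/Z(\mathsf G),
$$

with the convention $\langle uu\rangle=0$. Define

$$
g(u,v)=Z(\mathsf G)^{-2}\sum_{\gamma:u\to v}Z(\mathsf G\setminus\gamma)^2\prod_{e\in\gamma}w(e)\ \ge0,
$$

where the sum is over self-avoiding paths. In particular $g(u,u)=\langle u\rangle^2$. The first part of the next lemma is the identity of Heilmann and Lieb.

**Lemma 1.**

1. *$\langle uv\rangle-\langle u\rangle\langle v\rangle$ equals $g(u,v)$ if $u$ and $v$ are in different classes, and $-g(u,v)$ otherwise. In the latter case $g(u,v)\le\langle u\rangle\langle v\rangle$.*
2. *Let $\eta>0$, and let $\omega,\omega'$ be independent random matchings. The probability that $u$ is a monomer of $\omega$ and that its component in $\omega\cup\omega'$ ends at $v$ is $\eta^2g(u,v)$. Hence $\sum_vg(u,v)=\langle u\rangle/\eta$.*
3. *For distinct $v,v'\in I$ and $o,o'\in O$,*
$$
\langle ovo'v'\rangle-\langle ov\rangle\langle o'v'\rangle\le\langle ov'\rangle\langle o'v\rangle-\langle oo'\rangle\langle vv'\rangle .
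$$

*Proof.* The superposition of two matchings consists of doubled edges, alternating cycles and alternating paths, where a path may be a single vertex. In part 2, the two matchings on the component $\gamma$ of $u$ are determined by $\gamma$ and have weight $\eta^2\prod_{e\in\gamma}w(e)$. On $\mathsf G\setminus\gamma$ they are arbitrary. Summing over $v$ gives the probability $\eta\langle u\rangle$ that $u$ is a monomer.

Now partition a set of marked vertices into $A_1$ and $A_2$, and superpose matchings of $\mathsf G\setminus A_1$ and $\mathsf G\setminus A_2$. Every marked vertex is the end of a path, and the paths with two marked ends define a partial pairing $\pi$. A path has odd length exactly when its ends are in different classes. Hence each pair of $\pi$ consists either of vertices of different classes in the same part, or of vertices of the same class in different parts. We call such a $\pi$ compatible with the partition.

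Given a superposition with compatible $\pi$, there is exactly one way to split each path with a marked end between the two matchings. Neither the weight nor the number of ways to split the other components depends on the partition. Therefore

$$
\langle A_1\rangle\langle A_2\rangle=\sum_{\pi\text{ compatible}}F(\pi),
$$

with $F\ge0$ independent of the partition. For two marked vertices $u,v$, the nonempty pairing has $F=g(u,v)$. This proves part 1.

For part 3, the empty pairing is compatible with every partition, and it is the only one compatible with $\{o,o'\},\{v,v'\}$. A nonempty pairing compatible with the trivial partition is compatible with $\{o,v\},\{o',v'\}$ or with $\{o,v'\},\{o',v\}$. Comparing terms gives the claim. ∎

Next we compare two graphs. Let $\mathsf G$ have monomer weight $\eta$, and let $\mathsf G'$ have monomer weight $0$. Suppose that they share an induced weighted subgraph with vertex set $\Sigma$, with the same classes. We write edges as $(o,v)$, with $o$ in the class $O$. Let $\partial\Sigma$ consist of the edges of $\mathsf G$ with $o\notin\Sigma$, $v\in\Sigma$, and the edges of $\mathsf G'$ with $o\in\Sigma$, $v\notin\Sigma$.

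**Lemma 2.** *For $u\in\Sigma\cap I$ and any vertex $o_*$ in the class $O$ of $\mathsf G'$,*

$$
\langle uo_*\rangle'\le\mathbb 1_{o_*\in\Sigma}\langle uo_*\rangle+\eta\langle u\rangle\sum_{v\in\Sigma\cap I}\langle vo_*\rangle'+\sum_{(o,v)\in\partial\Sigma}w(o,v)\langle uo\rangle\langle vo_*\rangle' .
$$

*Proof.* After multiplication by $Z(\mathsf G)Z(\mathsf G')$, the left side is the weight of all pairs consisting of a matching $\omega$ of $\mathsf G$ and a perfect matching $\omega'$ of $\mathsf G'\setminus\{u,o_*\}$. Starting at $u$, follow edges of $\omega$ and $\omega'$ alternately. The edges of $\omega$ lead from $I$ to $O$, and those of $\omega'$ lead back. The walk is self-avoiding, since $u$ has no partner in $\omega'$. Stop it when it reaches $o_*$ inside $\Sigma$, reaches a monomer of $\omega$, or leaves $\Sigma$. Then exchange $\omega$ and $\omega'$ along the part of the walk inside $\Sigma$.

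- If the walk reached $o_*$, we obtain a matching of $\mathsf G\setminus\{u,o_*\}$ and a perfect matching of $\mathsf G'$, with the same weight.
- If it reached a monomer $v\in\Sigma\cap I$, we obtain a matching of $\mathsf G\setminus\{u\}$ and a perfect matching of $\mathsf G'\setminus\{v,o_*\}$. One factor $\eta$ is left over.
- If it left $\Sigma$, it did so along an edge $(o,v)\in\partial\Sigma$, which we delete. We obtain a matching of $\mathsf G\setminus\{u,o\}$ and a perfect matching of $\mathsf G'\setminus\{v,o_*\}$. The factor $w(o,v)$ is left over.

For a given stopping vertex or edge the map is injective, because the walk can be recovered from the new pair by starting at $u$. The three cases give the three terms. ∎

### 2.3 Discretization of the world lines

We allow an arbitrary finite set $\Lambda$ and a hopping term $-\sum_{x\ne y}t_{xy}a_y^\dagger a_x$ with $t_{xy}\ge0$. The on-site terms are as in (1.4). Let $Z={\rm Tr}\,{\rm e}^{-\beta H}$ and $m(x)=Z^{-1}{\rm Tr}\,a_x^\dagger{\rm e}^{-\beta H}$, and define $G$ as in (1.6). By the world line expansion, these traces are the increasing limits of the traces restricted to at most $N$ particles.

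Let $\beta/\varepsilon$ be a large integer. Put $M=\lceil1/(\varepsilon U)\rceil$ if $U<\infty$, and $M=1$ if $U=\infty$. Let $P(x,x)=1+\varepsilon\mu$ and $P(x,y)=\varepsilon t_{xy}$ for $x\neq y$.

Each point of $\Lambda\times(\varepsilon\mathbb Z/\beta\mathbb Z)$ carries $M$ slots. The graph $\mathsf G_\varepsilon$ has one $I$-vertex and one $O$-vertex for each slot, joined by an edge of weight $1$. In addition, each $O$-vertex at $(x,\tau)$ is joined to each $I$-vertex at $(y,\tau+\varepsilon)$ by an edge of weight $P(x,y)/M$, if this is nonzero. The monomer weight is $\eta=\varepsilon h/\sqrt M$. We define

$$
m_\varepsilon(x)=\sqrt M\,\langle u\rangle\quad(u\in I\text{ over }x),\qquad G_\varepsilon(X,Y)=\frac1M\sum_{u\in I\text{ at }X}\ \sum_{o\in O\text{ at }Y}\langle uo\rangle .
$$

**Lemma 3.** *As $\varepsilon\to0$, we have $Z(\mathsf G_\varepsilon)\to Z$, together with all derivatives in $h$, $\mu$ and the $t_{xy}$. Also $m_\varepsilon\to m$, and $G_\varepsilon\to G$ whenever the time difference converges in $[0,\beta)$. Moreover,*

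$$
1\le Z\le{\rm e}^{C|\Lambda|},\qquad G_\varepsilon\le C_\Lambda,\qquad G\le C_\Lambda,
$$

*locally uniformly in $\beta$, $\mu$, $h$ and $\max_x\sum_yt_{xy}$.*

*Proof.* A matching is a family of world lines through distinct slots. A slot is empty if its two vertices are matched to each other, an $I$-monomer starts a line, and an $O$-monomer ends one. The empty family shows that $Z(\mathsf G_\varepsilon)\ge1$. Both classes contain the same number of monomers, so we may give them the weights $\varepsilon h/M$ and $\varepsilon h$, respectively.

Encode occupation numbers $\mathbf n$ by monomials $z^{\mathbf n}$, so that $a_x^\dagger=z_x$ and $a_x=\partial/\partial z_x$. Ending or moving each particle amounts to the substitution $z_x\mapsto\varepsilon h+\sum_yP(x,y)z_y$. If $k$ particles arrive at a site and $j$ lines start there, the sum over their slots gives

$$
D(k)\binom{M-k}{j}\Big(\frac{\varepsilon h}M\Big)^j=D(k+j)\frac{(\varepsilon h)^j}{j!},\qquad D(k)=\prod_{i=0}^{k-1}\Big(1-\frac iM\Big).
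$$

Let $D$ also denote the operator that multiplies $z^{\mathbf n}$ by $\prod_xD(n_x)$. Then

$$
Z(\mathsf G_\varepsilon)={\rm Tr}\,T^{\beta/\varepsilon},\qquad Tf=D\big[{\rm e}^{\varepsilon h\sum_xz_x}f(Pz+\varepsilon h)\big].
$$

Differentiating with respect to local monomer weights shows that $m_\varepsilon$ is obtained by inserting a factor $z_x$ next to the exponential. For $G_\varepsilon$ one also replaces $f$ by $\partial f/\partial z_y$ at the time of $Y$.

On polynomials of degree at most $N$, taken affine in each variable if $U=\infty$, the compression of $T$ is $1-\varepsilon H+O(\varepsilon^2)$. Convergence therefore holds for the restricted traces, and it remains to control large particle numbers.

Since $D(k)\le{\rm e}^{-k(k-1)/2M}$, for every $K$ we have $D(k)\le{\rm e}^{\varepsilon(C_K-Kk)}$. For $f$ with nonnegative coefficients write $f[\zeta]=f(\zeta,\dots,\zeta)$. With $b=|\mu|+\max_x\sum_yt_{xy}$ and $0<\zeta\le1$,

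$$
(Tf)[\zeta]\le{\rm e}^{\varepsilon(C_K+h)|\Lambda|}\,f\big[\zeta{\rm e}^{-\varepsilon K}(1+\varepsilon b)+\varepsilon h\big].
$$

Given $\zeta_0\in(0,1)$, choose $K$ so large that the argument on the right is at most $\zeta\zeta_0^{\varepsilon/\beta}$ for all $\zeta\in[\zeta_0,1]$ and small $\varepsilon$. Iterating gives

$$
(T^{\beta/\varepsilon}z^{\mathbf n})[1]\le{\rm e}^{C|\Lambda|}\zeta_0^{|\mathbf n|}.\tag{2.1}
$$

Inserting $z_x$ does not increase this bound. By cyclicity of the trace, $\partial/\partial z_y$ may be taken to act first, at the cost of a factor $|\mathbf n|/\zeta_0$. Summing (2.1) over $\mathbf n$ gives the stated bounds.

In a history that exceeds $N$ particles, $|\mathbf n|$ plus the number of started lines is at least $N$. Using (2.1) with ${\rm e}h$ in place of $h$ and $\zeta_0<1/{\rm e}$, we see that such histories have total weight $O({\rm e}^{-N})$, uniformly in $\varepsilon$. This proves convergence.

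For complex parameters, $|Z(\mathsf G_\varepsilon)|$ is bounded by its value at their absolute values. The derivatives therefore converge by Vitali's theorem. ∎

### 2.4 Correlation inequalities

Consider two systems on sets $\Lambda$ and $\Lambda'$ with the same $\beta,\mu,U$. The first has source $h$, and the second has none. Suppose that both contain a set $S$ within which their hopping amplitudes agree. Let $\partial S$ consist of the ordered pairs $(b,b')$ with $b\in\Lambda\setminus S$, $b'\in S$, and those with $b\in S$, $b'\in\Lambda'\setminus S$. In each case $t_{bb'}$ is the amplitude in the corresponding system.

**Lemma 4** (Simon–Lieb inequality). *For $x\in S$ and $y\in\Lambda'$,*

$$
\begin{aligned}
G'(X,Y)\le{}&\mathbb 1_{y\in S}\,G(X,Y)+h\,m(x)\sum_{b\in S}\int_0^\beta G'((b,\sigma),Y)\,{\rm d}\sigma\\
&+\sum_{(b,b')\in\partial S}t_{bb'}\int_0^\beta G(X,(b,\sigma))\,G'((b',\sigma),Y)\,{\rm d}\sigma .
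\end{aligned}\tag{2.2}
$$

*Proof.* Apply Lemma 2 with $\Sigma$ the set of all vertices over $S$. Sum over the slots of $u$ and $o_*$ and divide by $M$. Since the edges of $\partial\Sigma$ have the slot-independent weights $\varepsilon t_{bb'}/M$, the result is (2.2) for $G_\varepsilon$ and $G'_\varepsilon$, with Riemann sums in place of the integrals. Lemma 3 and dominated convergence finish the proof. ∎

We return to the torus, where $m(x)=m$ is constant. Put

$$
\chi=\chi_L(h,B)=\frac mh,\qquad s=-h\,\partial_h\ln\chi .
$$

**Lemma 5.** *For $h>0$ we have $\partial_h\psi_L=2\beta m$, $0\le s\le2$, and*

$$
G_L\ge m^2,\qquad\sum_y\int_0^\beta\big(G_L(X,(y,\tau))-m^2\big)\,{\rm d}\tau\le\chi,\tag{2.3}
$$

$$
\Delta_B\psi_L\ge\frac{s^2}{8\pi}-\sqrt{\beta hm},\tag{2.4}
$$

$$
\partial_\mu^2\psi_L\le4\beta\chi\sup G_L .\tag{2.5}
$$

*Proof.* We work on $\mathsf G_\varepsilon$ and pass to the limit by Lemma 3.

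By symmetry, $\langle u\rangle$ is constant on each class. The two constants agree, since the classes contain equally many monomers. Their value is $q=m_\varepsilon/\sqrt M$. Each site carries $\mathcal M=M\beta/\varepsilon$ vertices of each class, and

$$
\mathcal M\eta q=\beta hm_\varepsilon,\qquad\varepsilon q/\eta=m_\varepsilon/h .
$$

Counting monomers gives $h\,\partial_h\ln Z(\mathsf G_\varepsilon)=2L^2\beta hm_\varepsilon$. The bounds (2.3) follow from parts 1 and 2 of Lemma 1.

Write $v\sim u$ if $v$ and $u$ are in the same class. Since $\partial_\eta q=\sum_v(\langle uv\rangle-\langle u\rangle\langle v\rangle)$, Lemma 1 gives

$$
s_\varepsilon:=1-\frac{\eta\,\partial_\eta q}q=\frac{2\eta}q\sum_{v\sim u}g(u,v)\in[0,2].\tag{2.6}
$$

To prove (2.4), let $J(\omega)\in\mathbb Z^2$ be the sum of the spatial steps in a matching $\omega$. For independent $\omega$ and $\omega'$,

$$
\Delta_B\ln Z(\mathsf G_\varepsilon)=\tfrac12\,\mathbb E\,|J(\omega)-J(\omega')|^2 .
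$$

The difference is a sum over the components of $\omega\cup\omega'$. Exchanging $\omega$ and $\omega'$ on one component preserves the weight and reverses that component's contribution, so the cross terms vanish. An alternating path from $u$ to $v$ contributes $\pm(x_v-x_u)$ modulo $L$, where $x_u$ is the site of $u$. If $v\sim u$ and $v\ne u$, exactly one of its ends is a monomer of $\omega$. By part 2 of Lemma 1,

$$
\Delta_B\ln Z(\mathsf G_\varepsilon)\ge\frac{\eta^2}2\sum_{u\in I\cup O}\ \sum_{v\sim u}g(u,v)\,|x_u-x_v|^2 .\tag{2.7}
$$

Fix $u$ and define

$$
\phi(x)=\frac1{\mathcal Mq^2}\sum_{v\sim u,\ x_v=x_u+x}g(u,v).
$$

Part 1 of Lemma 1 shows that $0\le\phi\le1$, and (2.6) shows that $\nu:=\sum_x\phi(x)=s_\varepsilon/(2\beta hm_\varepsilon)$. At most $\pi(r+1)^2$ sites satisfy $|x|\le r$. Hence

$$
\sum_x\phi(x)|x|^2\ge\int_0^\infty2r\big[\nu-\pi(r+1)^2\big]_+\,{\rm d}r\ge\frac{\nu^2}{2\pi}-\nu^{3/2}.
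$$

There are $2L^2\mathcal M$ choices of $u$, so the right side of (2.7) is at least

$$
L^2(\beta hm_\varepsilon)^2\Big(\frac{\nu^2}{2\pi}-\nu^{3/2}\Big)\ge L^2\Big(\frac{s_\varepsilon^2}{8\pi}-\sqrt{\beta hm_\varepsilon}\Big).
$$

This proves (2.4).

Finally, $\mu$ enters only through the edges of weight $(1+\varepsilon\mu)/M$. Thus $\partial_\mu^2\ln Z(\mathsf G_\varepsilon)$ is $(\varepsilon/M)^2$ times the sum of $\langle ovo'v'\rangle-\langle ov\rangle\langle o'v'\rangle$ over pairs $(o,v)$, $(o',v')$ of such edges, the first term being absent if they meet. By parts 3 and 1 of Lemma 1, each summand is at most

$$
g(o,v')\langle o'v\rangle+q^2\big(g(o',v)+g(o,o')+g(v,v')\big).
$$

In the limit, the first term contributes at most $\beta L^2\chi\sup G_L$, by (2.3). Each of the other three contributes at most $\beta L^2m^2\chi$, by part 2 of Lemma 1. Since $m^2\le G_L$, we obtain (2.5). ∎

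We record some consequences. By Lemma 3, $0\le\psi_L\le C$, locally uniformly in the parameters. By (2.3) and convexity in $\ln t$,

$$
4\beta t\,m^2\le t\,\partial_t\psi_L\le C .\tag{2.8}
$$

Since $s\ge0$, the function $\chi_L$ decreases in $h$. Its limit at $h=0$ is $\chi_L(0,B)=\partial_hm|_{h=0}=\sum_x\Gamma_L(x)$. Integrating $\partial_h\psi_L=2\beta h\chi_L$ gives

$$
\beta h^2\chi_L(h,B)\le\psi_L(h,B)-\psi_L(0,B)\le\beta h^2\chi_L(0,B).\tag{2.9}
$$

### 2.5 A finite-volume criterion

Let $S_R=\{x:|x|_\infty\le R\}$. Use Lemma 4 with $S=S_R$ and $x=0$, taking as second system a torus with $L\ge2R+3$ and keeping the first system fixed. Let

$$
\theta=\beta hm(0)|S_R|+\sum_{(b,b')\in\partial S_R}t_{bb'}\int_0^\beta G(X,(b,\sigma))\,{\rm d}\sigma
$$

be the total coefficient of $G'$ on the right side of (2.2), and let $C_1=\sup G$. By translation invariance, the zero-source function $G_L$ satisfies

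$$
G_L(X,Y)\le C_1\mathbb 1_{|x-y|_\infty\le R}+\theta\sup_{|x'-x|_\infty\le R+1}G_L(X',Y).
$$

Suppose that $\theta<1$. As $G_L$ is bounded, we first get $\sup G_L\le C_1/(1-\theta)$. Iteration then gives

$$
G_L(X,Y)\le\frac{C_1}{1-\theta}\,\theta^{\lfloor|x-y|_\infty/(R+1)\rfloor}\qquad\text{for all }L\ge2R+3.\tag{2.10}
$$

We call $(\beta,\mu,B)$ *normal* if $\liminf_L\chi_L(0,B)<\infty$. Thus $\theta<1$ implies normality.

**Lemma 6.**

1. *Every normal point has a neighborhood in which, at zero source and for all large $L$, $G_L(X,Y)\le C{\rm e}^{-\kappa|x-y|}$ with uniform constants. In particular, the normal points form an open set.*
2. *At a point with $|B|\le1$ that is not normal,*
$$
\chi_L(h,B)\ge c\min\{h^{-2/3},L-5\}\qquad\text{for }0<h\le1,\tag{2.11}
$$
*where $c>0$ depends only on $\beta$ and $t$.*

*Proof.* Put $t_B=t{\rm e}^{|B|}$. Suppose that for some $L_1$ and $h>0$ the number $\chi=\chi_{L_1}(h,B)$ satisfies

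$$
L_1>32t_B\chi+5,\qquad\beta h^2\chi(1+t_B\chi)^2<\frac1{2000}.\tag{2.12}
$$

Take this torus as the first system, and let $R_0=\lceil16t_B\chi\rceil$, so that $2R_0+3\le L_1$. An ordered pair of neighbors belongs to $\partial S_R$ for at most one $R$. By (2.3),

$$
\sum_{R=1}^{R_0}\ \sum_{(b,b')\in\partial S_R}t_{bb'}\int_0^\beta\big(G(X,(b,\sigma))-m^2\big)\,{\rm d}\sigma\le4t_B\chi .
$$

Hence the inner sum is at most $1/4$ for some $R\le R_0$. There are $8(2R+1)$ pairs of neighbors in $\partial S_R$, and $2R+1\le32(1+t_B\chi)$. For this $R$,

$$
\theta\le\tfrac14+\beta h^2\chi(2R+1)^2+8(2R+1)\beta t_Bh^2\chi^2\le\tfrac14+1280\,\beta h^2\chi(1+t_B\chi)^2<0.9 .
$$

For fixed $L_1$ and $h$, the conditions (2.12) are open in $(\beta,\mu,B)$. They therefore imply (2.10) uniformly in a neighborhood.

At a normal point, $\chi_L(h,B)\le\chi_L(0,B)\le C$ along a sequence of $L$. Then (2.12) holds for small $h$ and a large $L_1$ from this sequence, which proves part 1. At any other point, (2.12) fails for every $L_1$ and $h$, which gives (2.11). ∎

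### 2.6 Quantization of the current

We now fix $(\beta,\mu)$ and speak of normal values of $B$. The current is $j_L(B)=\nabla_B\psi_L(0,B)$.

**Lemma 7.** *If $B$ is normal, there are $j\in\mathbb Z^2$ and $\delta>0$ such that $|j_L(B')-j|\le C{\rm e}^{-cL}$ for $|B'-B|\le\delta$ and large $L$.*

*Proof.* Writing $0$ and $e_i$ for the corresponding points at time zero, the $i$-th component of the current is

$$
\beta\big(t_{0e_i}G_L(e_i,0)-t_{e_i0}G_L(0,e_i)\big).\tag{2.13}
$$

Conjugating the zero-source Hamiltonian by $\exp\sum_x\varphi(x)n_x$ multiplies both $t_{xy}$ and $G(X,Y)$ by ${\rm e}^{\varphi(y)-\varphi(x)}$. It therefore leaves (2.13) unchanged.

Let $R=\lfloor L/4\rfloor$ and $L'\in\{L,L+1\}$. We compare the torus $\Lambda_L$ at $B'$ with the torus $\Lambda_{L'}$ at $B$, the latter conjugated with a function $\varphi$ equal to $(B'-B)\cdot x$ on $S_{R+1}$. The two systems have the same amplitudes on all bonds that meet $S_R$.

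Apply Lemma 4 with $h=0$ and $S=S_R$, once for each order of the two systems. The two-point functions in (2.13) then differ by at most a boundary sum. By Lemma 6 this sum is at most $CR\,{\rm e}^{-2\kappa R+2\delta R}$, provided $\delta$ is small. Taking also $\delta<\kappa/2$, we obtain

$$
|j_L(B')-j_{L'}(B)|\le C{\rm e}^{-cL}.
$$

Thus $j_L(B)$ converges exponentially fast to some $j$, and $j_L(B')$ converges to the same limit.

It remains to show that $j\in\mathbb Z^2$. Under the world line measure at $B'$, the integer $W_i$ has mean $Lj_{L,i}(B')$ and variance $\partial_{B_i}j_{L,i}(B')$. By the mean value theorem, this variance is $O({\rm e}^{-cL})$ at some $B'$ between $B$ and $B+\delta e_i$. The mean of an integer random variable is within one standard deviation of an integer. Hence ${\rm dist}(Lj_i,\mathbb Z)\to0$ as $L\to\infty$, and $j_i=(L+1)j_i-Lj_i$ is an integer. ∎

**Lemma 8.** *If $B=0$ is not normal, there is an $r_0\in(0,1]$ such that no $B$ with $|B|\le r_0$ is normal.*

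*Proof.* In each particle number sector we use the matrix inequality $|{\rm Tr}\,{\rm e}^A|\le{\rm Tr}\,{\rm e}^{(A+A^\dagger)/2}$ [5, Sec. IX.3]. The self-adjoint part of $H(0,B)$ has hopping amplitudes at most $t\cosh|B|$, and the partition function increases with these amplitudes. With the upper bound in (2.8), which also holds at $h=0$, we get

$$
0\le p_L(B)\le C\ln\cosh|B|\le C|B|^2\qquad\text{for }|B|\le1 .
$$

By convexity, $|j_L(B)|\le1/2$ on some disc $|B|\le r_0$ independent of $L$.

Suppose that a point $B$ of this disc is normal. Lemma 7 forces $j_L(B)\to0$, so $p_L(B)\le B\cdot j_L(B)\to0$. Since $\psi_L(h,\cdot)$ is even and convex, $\psi_L(h,0)\le\psi_L(h,B)$. Together with (2.9), this yields

$$
\beta h^2\chi_L(h,0)\le\psi_L(h,B)-\psi_L(0,B)+p_L(B)\le\beta h^2\chi_L(0,B)+p_L(B).
$$

By part 1 of Lemma 6, $\chi_L(0,B)$ is bounded. Hence $\limsup_L\chi_L(h,0)\le C$ for every $h>0$, which contradicts (2.11). ∎

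### 2.7 Final lower bound

We can now prove Theorem 1. The two alternatives clearly exclude each other.

Suppose first that $B=0$ is normal. Lemma 6 gives the decay of $G_L$. Since $j_L(0)=0$, Lemma 7 holds with $j=0$, and integration gives the bound on $p_L$. Thus (N) holds. Conversely, (N) implies normality, so the normal phase is open by Lemma 6.

Suppose now that $B=0$ is not normal. Take as first system in Section 2.5 a torus with $L\ge2R+3$ and $h=0$. Then necessarily

$$
1\le\theta\le2t\sum_{R\le|x|_\infty\le R+1}\Gamma_L(x),
$$

which is (1.7).

To prove (1.8), let $r_0$ be as in Lemma 8. For large $\ell$, put $h_0={\rm e}^{-\ell}$ and

$$
\Psi_L(B)=\frac1\ell\int_{h_0}^1\psi_L(h,B)\,\frac{{\rm d}h}h .
$$

By (2.8), $m\le C$ for $h\le1$ and $|B|\le r_0$. Therefore $|\Psi_L(B)-\psi_L(0,B)|\le C/\ell$. For $L\ge5+h_0^{-2/3}$ and $|B|\le r_0$, the bound (2.11) gives

$$
\frac1\ell\int_{h_0}^1s\,\frac{{\rm d}h}h=\frac1\ell\ln\frac{\chi_L(h_0,B)}{\chi_L(1,B)}\ge\frac23-\frac C\ell .
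$$

Averaging (2.4) and using the Cauchy–Schwarz inequality, we find

$$
\Delta\Psi_L(B)\ge\frac1{8\pi}\Big(\frac23\Big)^2-\frac C\ell=\frac1{18\pi}-\frac C\ell\qquad\text{for }|B|\le r_0 .\tag{2.14}
$$

The mean value inequality for subharmonic functions now shows that, for $r\le r_0$,

$$
\bar p_L(r)\ge\frac{r^2}4\Big(\frac1{18\pi}-\frac C\ell\Big)-\frac C\ell .
$$

Letting $L\to\infty$ and then $\ell\to\infty$ gives (1.8). By (1.5), $\rho_{\rm s}\lambda^2\ge4\pi/(72\pi)=1/18$. Theorem 1 is proved. ∎

The superfluid density measured by a real twist in the presence of the source is $\rho_{\rm s}(h,L)=(2\beta t)^{-1}\partial_{B_1}^2\psi_L(h,0)$. Evaluating (2.14) at $B=0$ shows that, in case (S),

$$
\liminf_{\ell\to\infty}\,\liminf_{L\to\infty}\frac1\ell\int_{{\rm e}^{-\ell}}^1\rho_{\rm s}(h,L)\,\lambda^2\,\frac{{\rm d}h}h\ge\frac1{18}.\tag{2.15}
$$

### 2.8 Proofs of Theorem 2 and Corollary 1

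For part 1 of Theorem 2, take a single site with $h=0$ as the first system in Section 2.5, with $R=0$. Then $\theta=4t\chi_{\rm site}$, and (2.10) applies.

For part 2, let $B=0$ and let $\mu$ vary in a compact interval. The density $\rho_L=\beta^{-1}\partial_\mu\psi_L$ is bounded for $h\le1$, by convexity. Since $H$ is now self-adjoint, the Cauchy–Schwarz inequality and convexity in the time difference give $G_L\le1+\rho_L\le C$. Also, $\psi_L$ is convex in $h$, so $m$ increases with $h$.

We use Hohenberg's bound [19]. Bogoliubov's inequality for the operators $\sum_x{\rm e}^{ik\cdot x}n_x$ and $\sum_x{\rm e}^{-ik\cdot x}a_x$, summed over the Brillouin zone, gives

$$
m^2L^{-2}\sum_k\frac1{|k|^2+h}\le C .
$$

Thus $m\le C|\ln h|^{-1/2}$ for small $h$ and $L\ge h^{-1}$, uniformly in $\mu$.

Display the dependence on $\mu$ by writing $\psi_L(h;\mu)$. We have $0\le\psi_L(h;\mu)-\psi_L(0;\mu)\le2\beta hm$, and $\partial_\mu^2\psi_L(h;\mu)\le Cm/h$ by (2.5). Choosing $h=\delta$, we obtain for large $L$

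$$
\psi_L(0;\mu+\delta)+\psi_L(0;\mu-\delta)-2\psi_L(0;\mu)\le C\delta\,|\ln\delta|^{-1/2}.
$$

The limiting convex function of $\mu$ therefore has equal left and right derivatives.

The functions $\psi_L(h,0)$ are locally bounded uniformly in $L$, and convex in $\beta$ and in $\mu$ separately. They are thus locally equicontinuous in $(\beta,\mu)$, and the pressure is continuous. Being convex and differentiable in $\mu$, it has a jointly continuous $\mu$-derivative. This proves Theorem 2. ∎

Finally, consider a boundary point of the normal phase. It satisfies (S), because the normal phase is open. This gives the jump of $\rho_{\rm s}$, and Theorem 2 gives the continuity of the density.

Suppose that $\liminf_L\chi_L(0,0)$ stayed bounded along a sequence of parameters approaching this point. By (2.9) and equicontinuity, we would have $\liminf_L[\psi_L(h,0)-\psi_L(0,0)]\le Ch^2$ at the boundary point, for every $h>0$. This contradicts (2.9) and (2.11) for small $h$, and Corollary 1 follows. ∎
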